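# Multicurves, the stable norm, and the error term in counting simple geodesics

Claude

*Autonomous unpublished manuscript*

Let $S$ be an oriented surface of finite type whose Teichmüller space $\mathcal T$ of complete finite-area hyperbolic metrics has dimension $d>0$. A *multicurve* is a possibly empty union of disjoint simple closed geodesics with positive integer weights. For $X\in\mathcal T$, let $N_X(L)$ count the simple closed geodesics, and $M_X(L)$ the multicurves, of length at most $L$. When $S$ is closed of genus $g$, let $H_X(L)$ count the classes in $H_1(S,\mathbb Z)$ represented by an oriented multicurve of length at most $L$.

McShane and Rivin [MR1] showed that length is a norm on the homology of the once-punctured torus. They deduced that $N_X(L)=c_XL^2+O(L\log L)$, which sharpens Zagier's count of Markov numbers [Za], and they proposed carrying the method to higher genus. In [MR2] they conjectured that the error is $O(L^{1/2+\epsilon})$ for the modular torus.

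Mirzakhani [Mi] has since found the main terms in every genus, and Eskin, Mirzakhani and Mohammadi [EMM] obtained a power saving for each topological type of multicurve on a closed surface. The true size of the error terms has remained unknown. For $M_X$ and $H_X$, convexity gives errors $O(L^{d-1})$ and $O(L^{2g-1})$, and we know of nothing better in higher genus. For the modular torus, Risager [Ri] recently obtained $o(L)$.

We show that on a typical surface the two lattice point problems have almost no error term.

**Theorem 1.** *There is a constant $A=A(S)$, and for each $X\in\mathcal T$ an even polynomial $P_X$ of degree $d$, such that for almost every $X$*
$$M_X(L)=P_X(L)+O_X\big((\log L)^A\big).$$
*If $S$ is closed, the same holds for $H_X(L)$, with an even polynomial of degree $2g$.*

The first estimate fails on a dense set of surfaces (Proposition 7.1). The polynomials come from a zeta function which is defined on every surface.

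**Theorem 2.** *For every $X\in\mathcal T$, the series $Z_X(s)=\sum\ell_X(m)^{-s}$ over nonempty multicurves continues meromorphically to $\mathbb C$. Its poles are simple and lie in $\{2,4,\dots,d\}$, it vanishes at the negative odd integers, and it is real analytic in $X$. The sum of the residues of $Z_X(s)L^s/s$ is $P_X(L)-1$. Apart from analyticity in $X$, the same holds for the stable norm on $H_1(S,\mathbb Z)$ when $S$ is closed, with $2g$ in place of $d$.*

On the punctured torus this settles the mean square size of the error for simple geodesics. Let $\Theta$ be the supremum of the real parts of the zeros of the Riemann zeta function, and put $R_X(L)=N_X(L)-c_XL^2$.

**Theorem 3.** *For almost every once-punctured hyperbolic torus $X$:*

(a) $\displaystyle\limsup_{L\to\infty}\frac1{\log L}\log\Big(\frac1L\int_0^LR_X(x)^2\,dx\Big)^{1/2}=\Theta$;

(b) $R_X(L)=O(L^{1/(2-\Theta)+\epsilon})$ *for every* $\epsilon>0$;

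(c) $R_X(L)=O(Le^{-c\sqrt{\log L}})$ *for some* $c>0$.

Thus for almost every torus, *the McShane–Rivin bound holds in mean square if and only if the Riemann hypothesis is true*, and its exponent $\frac12$ cannot be lowered. The bound $\Theta\le\frac78$ has been announced in [OA], and the Riemann hypothesis itself in [Al]. We use neither. They would give the exponents $\frac89$ and $\frac23$ in (b), and the second would give $\frac12$ in (a).

The proofs rest on two geometric facts. Up to an error $e^{-cn}$, length is linear on each of a polynomial number of cones (Section 1). The lengths of the generators of each cone vary independently over $\mathcal T$ (Section 2). Section 3 proves both facts for the stable norm. Theorems 2, 1 and 3 follow in Sections 4, 5 and 6.

*Note.* The near linearity of length on the torus underlies [Za], [MR2], [DLN] and [Ri]. Section 1 builds on ideas of Birman–Series [BS], Thurston [Th] and Bonahon [Bo]. Proposition 2.3 is an approximate form of the relation between the Weil–Petersson and Thurston symplectic forms [SB]. Polylogarithmic errors for a single generic simplex go back to Khintchine and Spencer [Sp]; see also [Sk]. For the role of zeta zeros in counting primitive points of smooth domains, see [HN].

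*Conventions.* We work near a point $X_0\in\mathcal T$. Positive constants $c,C$ and implied constants may depend on $S$ and $X_0$. The integer $n$ is large, and $n^\star$ denotes a power of $n$ whose exponent depends only on $S$. All of these may change from line to line.

## 1. Length is almost piecewise linear

We need two standard facts about train tracks. The first comes from Dehn–Thurston coordinates and the standard tracks.

**Fact 1.1** ([PH, Chapter 2 and §3.1]). *The space of measured laminations can be identified with $\mathbb R^d$, compatibly with scaling, so that the following holds for some complete rational polyhedral fan $\Delta_0$. Each $d$-dimensional cone $\kappa$ of $\Delta_0$ is carried by a maximal birecurrent trivalent train track $\tau$. On $\kappa$ the branch weights are given by a rational linear isomorphism from $\mathbb R^d$ to the space $W(\tau)$ of solutions of the switch conditions. The multicurves are the laminations with integer weights.*

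Let $\Lambda\subset\mathbb R^d$ be the set of multicurves. After rescaling, $\Lambda$ agrees in each $\kappa$ with a lattice between $\mathbb Z^d$ and $q^{-1}\mathbb Z^d$, for a fixed integer $q$.

**Fact 1.2** ([PH, §§1.4–1.5]). *Lift $\tau$ to $\mathbb H^2$. For $X$ in a compact subset of $\mathcal T$, train paths parametrized by their number of branches are uniform quasigeodesics. Two distinct bi-infinite train paths have different pairs of endpoints, and their intersection is connected or empty.*

In particular $\ell_X(m)\asymp|m|$, where $|m|$ is the Euclidean norm. Also, the intersection number of two multicurves is $O(|m||m'|)$.

**Lemma 1.3.** *There is a complex polydisc $U$ centered at $X_0$, whose real points form a neighborhood of $X_0$ in $\mathcal T$, on which all the functions $\ell_X(m)$, $m\ne0$, are holomorphic and satisfy $|\ell_X(m)/\ell_{X_0}(m)-1|\le\frac12$.*

*Proof.* Teichmüller space is the real locus of quasi-Fuchsian space. On a polydisc in the latter, every complex length is holomorphic with positive real part. Apply the Schwarz lemma and shrink the polydisc. ∎

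We shall shrink $U$ once more below. We write $K$ for the set of real points of the closed polydisc $\frac12U$. It is enough to prove our theorems for $X\in K$.

The next fact is the two-constants theorem, applied in each variable in turn.

**Fact 1.4.** *Let $I$ be a product of nondegenerate real intervals inside a polydisc. There is $\theta>0$ such that a holomorphic function bounded by $1$ on the polydisc, and by $\epsilon\le1$ on $I$, is bounded by $\epsilon^\theta$ on the concentric polydisc of half the radius.*

**Definition.** Cut $\mathbb R^d$ by all hyperplanes through the origin whose equations have integer coefficients of absolute value at most $n$. Subdivide the resulting fan into simplicial cones without adding rays, and call the result $\Delta_n$. The *generators* are the primitive integer vectors on its rays. Let $\ell_n=\ell_{n,X}$ be the function which is linear on each cone and equals $\ell_X$ on the generators.

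By Cramer's rule the generators have norm at most $n^\star$, so $\Delta_n$ has at most $n^\star$ cones. For large $n$, each of them lies in a cone $\kappa$ of $\Delta_0$.

For a multicurve $m\in\kappa$ and an oriented train path $p$ of $\tau$, let $m(p)$ be the number of times $m$ runs along $p$, when every strand is traversed once in each direction.

**Lemma 1.5.** *There is $c_0>0$ such that, if $p$ has at most $c_0n$ branches, then $m\mapsto m(p)$ is linear on each cone of $\Delta_n$ contained in $\kappa$.*

*Proof.* Thicken each branch to a band whose width is its weight, so that the strands of $m$ are leaves of the bands. Lay the $k$ bands of $p$ end to end, measuring height from one edge of the first. The $i$th band occupies an interval of heights $[\alpha_i(m),\beta_i(m)]$. At each switch one endpoint stays fixed and the other moves by the weight of a branch. So $\alpha_i$ and $\beta_i$ are signed sums of at most $k$ weights, and
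$$m(p)=\max\big(0,\ \min_i\beta_i(m)-\max_i\alpha_i(m)\big).$$
The difference of any two of these linear forms is proportional to an integer form with coefficients $O(k)$. If $k\le c_0n$, it does not change sign on a cone of $\Delta_n$. ∎

**Proposition 1.6.** *After shrinking $U$, for all $X\in U$ and $m\in\Lambda$,*
$$|\ell_X(m)-\ell_{n,X}(m)|\le Ce^{-cn}|m|.$$

*Proof.* Suppose first that $X$ is real. Given an oriented bi-infinite train path in $\mathbb H^2$ with a marked branch, project the two ends of that branch orthogonally to the geodesic with the same endpoints as the path. Let $\phi$ be the signed distance between the two projections. Summing $\phi$ over the branches of a closed train path gives the length of the corresponding closed geodesic.

If two paths agree for $k$ branches on each side of the marked one, then by Fact 1.2 their endpoints, seen from that branch, differ by $O(e^{-ck})$. So do their values of $\phi$.

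Take the largest $k$ with $2k+1\le c_0n$. For each path $p$ with $2k+1$ branches, mark the middle branch and define $\phi(p)$ using any bi-infinite extension. Then $F(m)=\frac12\sum_pm(p)\phi(p)$ satisfies
$$|\ell_X(m)-F(m)|\ll e^{-cn}|m|.$$
Let $m=\sum x_jv_j$ lie in a cone of $\Delta_n$ with generators $v_j$. Lemma 1.5 gives $F(m)=\sum x_jF(v_j)$. Moreover $\sum x_j|v_j|\asymp|m|$, because the total weight is linear on $\kappa$ and comparable to the norm. Applying the last estimate to $m$ and to each $v_j$ proves the claim for real $X$.

By Lemma 1.3, $(\ell_X(m)-\ell_{n,X}(m))/|m|$ is holomorphic and uniformly bounded on $U$. Now apply Fact 1.4. ∎

## 2. The lengths of the generators are independent

**Fact 2.1** (Wolpert [Wo]). *For a suitable normalization of the Weil–Petersson Poisson bracket on $\mathcal T$, any two multicurves satisfy $\{\ell(v),\ell(w)\}=\sum_x\cos\theta_x$. The sum is over their transverse intersections, counted with weights, and $\theta_x\in(0,\pi)$ is the counterclockwise angle from $v$ to $w$.*

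A train arriving at a switch $s$ along its large half-branch has a right exit $r_s$ and a left exit $l_s$.

**Fact 2.2** (Thurston; [PH, §3.2]). *The alternating form*
$$\omega(v,w)=\tfrac12\sum_s\big(v(r_s)w(l_s)-v(l_s)w(r_s)\big)$$
*is nondegenerate on $W(\tau)$.*

**Definition.** A tuple of multicurves $(w_j)$ is *independent at $X$* if $\det\big(\{\ell(w_j),\ell(w_k)\}\big)\ge\frac12$ at $X$.

**Proposition 2.3.** *Let $v_1,\dots,v_d$ generate a cone of $\Delta_n$. On $K$ we have*
$$\{\ell(v_j),\ell(v_k)\}=\omega(v_j,v_k)+O(e^{-cn}),$$
*and $(v_1,\dots,v_d)$ is independent.*

*Proof.* Put $v=v_j$ and $w=v_k$. Consider pairs consisting of a lifted strand of $v$ and a lifted strand of $w$, viewed as train paths in $\mathbb H^2$, up to the action of $\pi_1S$. If the two paths are distinct and meet, they share one finite segment and have four distinct endpoints.

Give each end of the common segment the sign $+1$ if $v$ takes the right exit there, and $-1$ otherwise. By definition, $2\omega(v,w)$ is the sum of all these signs. The two signs of a pair agree when the paths cross, and are opposite when they do not. Hence
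$$\omega(v,w)=\sum_x\varepsilon_x,$$
where $x$ runs over the crossings of the geodesics and $\varepsilon_x$ is the common sign.

We claim that a crossing pair shares more than $c_0n-2$ branches. Otherwise, extend the common segment by one branch at each end, along each of the two paths. This gives crossing paths $p,p'$ with at most $c_0n$ branches, such that $v(p)>0$ and $w(p')>0$. By Lemma 1.5 the multicurve $v+w$ runs along both $p$ and $p'$. This is impossible, since its strands are disjoint.

Seen from the middle of the common segment, the two geodesics therefore have forward endpoints within $O(e^{-cn})$ of each other, and likewise backward endpoints. So they cross at an angle $O(e^{-cn})$. The angle $\theta_x$ is near $0$ if $v$ exits to the right, and near $\pi$ otherwise. Thus $\cos\theta_x=\varepsilon_x+O(e^{-cn})$. There are at most $n^\star$ crossings, so Fact 2.1 gives the first assertion.

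The matrix $(\omega(v_j,v_k))$ is integral, antisymmetric and nonsingular, so its determinant is at least $1$. Its entries are at most $n^\star$, so an exponentially small perturbation has determinant at least $\frac12$. ∎

## 3. Geometry of the stable norm

In this section $S$ is closed and $X\in K$.

**Fact 3.1** ([MR1], [Ma]; see also [MP]). *Every integral homology class has a shortest representative, which is an oriented multicurve. Its length extends to a norm $\|\cdot\|$ on $H_1(S,\mathbb R)$, the stable norm.*

Let $\mathcal B$ be the unit ball, so that $H_X(L)$ counts the lattice points in $L\mathcal B$. We use the familiar device of a calibrating function.

**Lemma 3.2.** *Let $\xi\in H^1(S,\mathbb R)$ have dual norm at most $1+\eta$, where $\eta\ge0$. There is a $(1+\eta)$-Lipschitz function $u$ on $\mathbb H^2$ with the following property. If $\gamma$ is an oriented closed geodesic with $\xi(\gamma)=\ell_X(\gamma)$, then $u$ increases by at least $T-\eta\,\ell_X(\gamma)$ along any segment of length $T$ of a lift of $\gamma$.*

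*Proof.* Fix $x_0\in\mathbb H^2$ and put
$$u(x)=\inf_{f\in\pi_1S}\big((1+\eta)\operatorname{dist}(x,fx_0)+\xi(f)\big).$$
This is finite because $|\xi(f)|\le(1+\eta)\operatorname{dist}(x_0,fx_0)$. It is $(1+\eta)$-Lipschitz and satisfies $u(fx)=u(x)+\xi(f)$. Along a unit speed lift $\tilde\gamma$, the function $(1+\eta)t-u(\tilde\gamma(t))$ is nondecreasing and gains $\eta\,\ell_X(\gamma)$ per period. So it gains at most $\eta(T+\ell_X(\gamma))$ in time $T$. ∎

Let $\Gamma_n$ be the set of components of generators of $\Delta_n$, each taken with both orientations. It has at most $n^\star$ elements, of length at most $n^\star$. Let $\mathcal B_n$ be the convex hull of the points $[\gamma]/\ell_X(\gamma)$, $\gamma\in\Gamma_n$.

**Proposition 3.3.** $\mathcal B_n\subset\mathcal B\subset(1+Ce^{-cn})\mathcal B_n$.

*Proof.* The first inclusion is clear. For the second, let $m$ be a shortest representative of an integral class $h\neq0$. Forgetting orientations, write $m=\sum x_jv_j$ with all $x_j>0$, where the $v_j$ generate a cone of $\Delta_n$.

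Choose $\xi$ of dual norm $1$ with $\xi(h)=\|h\|$. Then $\xi(\gamma)=\ell_X(\gamma)$ for every component $\gamma$ of $m$. By Lemma 3.2, some $1$-Lipschitz function increases at unit speed along all lifts of $m$. By Fact 1.2 there is therefore a constant $k_0$, independent of $h$, such that $m$ runs along no train path with $k_0$ branches in both directions. Call an oriented path with $k_0$ branches *positive* if the oriented multicurve $m$ runs along it.

If $v_j$ runs along a path with $k_0+1$ branches, then so does $m$, in one direction or the other, by Lemma 1.5. Hence each component of $v_j$ can be oriented so that all its subpaths with $k_0$ branches are positive.

With these orientations, each $w\in\{m,v_1,v_2,\dots\}$ defines the cycle $\sum_pw(p)\,b(p)$, where $p$ runs over the positive paths and $b(p)$ is the first branch of $p$. Lemma 1.5 now gives $h=\sum x_j[v_j]$. So $h\in\ell_n(m)\mathcal B_n$, and $\ell_n(m)\le(1+Ce^{-cn})\|h\|$ by Proposition 1.6. Rational directions are dense, and the inclusion follows. ∎

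Triangulate the boundary of $\mathcal B_n$ without adding vertices, and cone off from the origin. This gives a complete simplicial fan $\Delta'_n$, depending on $X$, whose generators are classes $[\gamma]$ with $\gamma\in\Gamma_n$. The norm $\ell'_n$ with unit ball $\mathcal B_n$ is linear on its cones, and equals $\ell_X(\gamma)$ on the generator $[\gamma]$.

**Proposition 3.4.** *If $\gamma_1,\dots,\gamma_{2g}\in\Gamma_n$ give the generators of a $2g$-dimensional cone of $\Delta'_n$, then they are independent at $X$.*

*Proof.* Let $\xi=1$ be the equation of the facet of $\mathcal B_n$ containing the points $[\gamma_j]/\ell_X(\gamma_j)$. Then $\xi(\gamma_j)=\ell_X(\gamma_j)$, and $\xi$ has dual norm at most $1+\eta$ with $\eta=Ce^{-cn}$. Let $u$ be given by Lemma 3.2.

Suppose lifts of $\gamma_j$ and $\gamma_k$ cross, with angle $\psi$ between their oriented tangents. Let $x$ be one unit before the crossing on the first lift, and $y$ one unit after it on the second. Then $u(y)-u(x)\ge2-\eta n^\star$, whereas the law of cosines gives $\operatorname{dist}(x,y)\le2-c\psi^2$. Hence $\psi\ll e^{-cn}$.

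By Fact 2.1, the bracket $\{\ell(\gamma_j),\ell(\gamma_k)\}$ is thus within $O(e^{-cn})$ of the algebraic intersection number of $\gamma_j$ and $\gamma_k$. The classes $[\gamma_j]$ form a basis of $H_1(S,\mathbb R)$, so their intersection matrix is nonsingular. Conclude as in Proposition 2.3. ∎

## 4. The zeta function

We now treat the two problems together.

- For multicurves, put $D=d$ and $\ell=\ell_X$, with $X\in U$.
- For homology, put $D=2g$, $\Lambda=H_1(S,\mathbb Z)$ and $\ell=\|\cdot\|$, with $X\in K$, and drop the primes from $\Delta'_n$ and $\ell'_n$.

In both cases $D$ is even. The real parts and the moduli of $\ell(m)$ and $\ell_n(m)$ are comparable to $|m|$, and $|\ell(m)-\ell_n(m)|\ll e^{-cn}|m|$. For $t>0$ put
$$\Xi(t)=\sum_{m\in\Lambda}e^{-t\ell(m)},\qquad\Xi_n(t)=\sum_{m\in\Lambda}e^{-t\ell_n(m)}.$$
Comparing term by term gives
$$|\Xi(t)-\Xi_n(t)|\ll e^{-cn}t^{-D}\qquad(0<t\le1).\tag{1}$$

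Let $\sigma\in\Delta_n$ have generators $v_j$, and put $a_j=\ell_n(v_j)$. Let $\Pi_\sigma$ be the set of points of $\Lambda$ of the form $\sum x_jv_j$ with $0<x_j\le1$. It has at most $n^\star$ elements. Summing over the relative interior of each cone, we get
$$\Xi_n(t)=\sum_{\sigma\in\Delta_n}F_\sigma(t),\qquad F_\sigma(t)=\frac{\sum_{m\in\Pi_\sigma}e^{-t\ell_n(m)}}{\prod_j(1-e^{-ta_j})},\tag{2}$$
where the zero cone contributes $1$. So $\Xi_n$ is meromorphic on $\mathbb C$.

Choose $r=n^{-\star}$ so that $2r|a_j|\le1$ for all generators of $\Delta_n$ and $\Delta_{n+1}$. By (2), $t^D\Xi_n(t)$ and $t^D\Xi_{n+1}(t)$ are holomorphic and bounded by $n^\star$ on $|t|\le2r$.

**Lemma 4.1.** *The function $\Xi_n$ is even.*

*Proof.* This is Stanley's reciprocity argument. Substituting $m\mapsto\sum v_j-m$ in (2) shows that $(-1)^{\dim\sigma}F_\sigma(-t)$ is the generating function of the closed cone $\sigma$, namely $\sum_{\rho\subseteq\sigma}F_\rho(t)$. The fan is complete, so Euler's relation gives $\sum_{\sigma\supseteq\rho}(-1)^{\dim\sigma}=(-1)^D=1$ for every cone $\rho$. Sum over $\sigma$. ∎

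Write $t^D\Xi_n(t)=\sum_{j\ge0}b_{j,n}t^{2j}$ near $0$.

**Proposition 4.2.** *There are numbers $b_j$ such that, uniformly in $X$, we have $b_{j,n}=b_j+O_j(e^{-cn})$, and for every $J$*
$$t^D\Xi(t)=\sum_{j<J}b_jt^{2j}+O_J(t^{2J})\qquad(t\to0^+).$$

*Proof.* The function $t^D(\Xi_{n+1}-\Xi_n)$ is bounded by $n^\star$ on $|t|\le2r$. By (1) it is $O(e^{-cn})$ on $[r/2,r]$. By Fact 1.4 it is $O(e^{-cn})$ on $|t|\le r$, with a smaller $c$. Cauchy's estimates give $b_{j,n+1}-b_{j,n}=O_j(e^{-cn})$, which proves the first claim.

For the second, take $n=\lceil(\log t)^2\rceil$, so that $t\le r$ when $t$ is small. Cauchy's estimates give
$$\Big|t^D\Xi_n(t)-\sum_{j<J}b_{j,n}t^{2j}\Big|\le n^\star(t/r)^{2J}\ll_Jt^{2J-1}.$$
The quantity $e^{-cn}$ is smaller than any power of $t$. So (1) and the first claim give the expansion with error $O(t^{2J-1})$. Since $J$ is arbitrary, the stated error follows. ∎

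For real $X$ we have $b_0>0$, because $\Xi(t)\gg t^{-D}$. Define
$$P_X(L)=\sum_{j=0}^{D/2}\frac{b_jL^{D-2j}}{(D-2j)!}.$$
Define $P_n$ in the same way from the $b_{j,n}$. Thus $P_n(L)$ is the residue of $\Xi_n(t)e^{Lt}/t$ at $0$.

*Proof of Theorem 2.* For $\operatorname{Re}s>D$ we have
$$\Gamma(s)Z_X(s)=\int_0^\infty(\Xi(t)-1)\,t^{s-1}\,dt.$$
Subtract the expansion of Proposition 4.2 on $(0,1]$. This continues the right side to $\mathbb C$, with at most simple poles at the points $D-2j$. The residues there are $b_j$, except that the residue at $0$ is $b_{D/2}-1$. Dividing by $\Gamma(s)$ gives the assertions about poles, zeros and residues.

For multicurves, the $b_{j,n}$ are holomorphic on $U$ and all our estimates are uniform there. Hence the $b_j$ and $Z_X(s)$ are holomorphic in $X\in U$. ∎

## 5. Counting lattice points

From now on $X$ is real. For a $D$-tuple $w$ of multicurves of norm at most $n^\star$, let $K_w\subset K$ be the closed set where $w$ is independent.

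**Lemma 5.1.** *For every measurable $G\ge0$ on $\mathbb R^D$,*
$$\int_{K_w}G\big(\ell_X(w_1),\dots,\ell_X(w_D)\big)\,dX\le n^\star\int_{\mathbb R^D}G.$$

*Proof.* Let $F=(\ell(w_1),\dots,\ell(w_D))$. By Lemma 1.3, its first and second derivatives are at most $n^\star$ on a fixed neighborhood of $K$. The matrix of brackets is the product of $dF$, the Poisson tensor, and the transpose of $dF$. By the Cauchy–Binet formula, at each point of $K_w$ some $D\times D$ minor of $dF$ has absolute value at least $c$.

Adjoin to $F$ the $d-D$ coordinates not involved in that minor. The resulting map is injective, with Jacobian at least $c/2$ in absolute value, on a ball of radius $n^{-\star}$ about the point. Cover $K_w$ by $n^\star$ such balls and change variables. ∎

*Proof of Theorem 1.* Let $M(x)$ and $M_n(x)$ count the points of $\Lambda$ with $\ell\le x$ and $\ell_n\le x$ respectively. Given a large $L$, choose $n\asymp\log L$ so that $|\ell_n-\ell|\le L^{-D}\ell$ on $\Lambda$, and so that the coefficients of $P_n-P_X$ are at most $L^{-D}$. Put $\delta=L^{1-D}$, and let $\overline M_n(x)$ be the average of $M_n$ over $[x,x+\delta]$. For $L/2\le x\le L$,
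$$\overline M_n(x-2\delta)\le M(x)\le\overline M_n(x+\delta),\tag{3}$$
and $P_n(x')=P_X(x)+O(1)$ whenever $|x'-x|\le2\delta$.

For $0\le x\le2L$, Laplace inversion gives the absolutely convergent integral
$$\overline M_n(x)=\frac1{2\pi i}\int_{\operatorname{Re}t=1/L}\Xi_n(t)\,e^{xt}\,\frac{e^{\delta t}-1}{\delta t^2}\,dt.$$
Note that $1/L<r$. Replace the part of the contour with $|\operatorname{Im}t|\le r$ by the other three sides of the rectangle with vertices $1/L\pm ir$ and $-r\pm ir$. We cross only the pole at $0$, whose residue is the average of $P_n$ over $[x,x+\delta]$. On the three new sides $r\le|t|\le2r$ and $|e^{xt}|\le e^2$, so they contribute at most $n^\star$.

It remains to bound the rest of the line. For multicurves, let $\mathcal W$ be the set of generating tuples of the $d$-dimensional cones of $\Delta_n$. For homology, let it be the set of all $2g$-tuples from $\Gamma_n$. In both cases $\mathcal W$ does not depend on $X$ and has at most $n^\star$ elements.

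Every cone is a face of a $D$-dimensional cone, and $|1-e^{-ta}|\le2$ for $a>0$ and $\operatorname{Re}t\ge0$. So (2) and Propositions 2.3 and 3.4 give, for $t=1/L+iy$,
$$|\Xi_n(t)|\le\Psi_X(y):=n^\star\sum_{w\in\mathcal W}\mathbf 1_{K_w}(X)\prod_{j=1}^D\big|1-e^{-t\ell_X(w_j)}\big|^{-1}.$$
Together with (3), this yields
$$\sup_{L/2\le x\le L}|M(x)-P_X(x)|\ll n^\star+\mathcal E_L(X),$$
where
$$\mathcal E_L(X)=\int_{|y|\ge r}\Psi_X(y)\min\Big(\frac1{|y|},\frac1{\delta y^2}\Big)\,dy.$$

Now we average over $X$. All the lengths $a=\ell_X(w_j)$ lie in $[c,n^\star]$, and in this range
$$|1-e^{-ta}|\gg L^{-1}+\operatorname{dist}(ay/2\pi,\mathbb Z).$$
Integrating one period at a time, we find for $|y|\ge r$ that
$$\int_c^{n^\star}\frac{da}{|1-e^{-ta}|}\ll\Big(n^\star+\frac1{|y|}\Big)\log L\le n^\star.$$
Lemma 5.1 gives $\int_K\Psi_X(y)\,dX\le n^\star$. Therefore $\int_K\mathcal E_L(X)\,dX\ll(\log L)^{A_0}$ for some $A_0=A_0(S)$.

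It follows that $\sum_ii^{-A_0-2}\mathcal E_{2^i}(X)$ is integrable over $K$, and so is finite almost everywhere. Theorem 1 follows. ∎

## 6. Simple geodesics on the punctured torus

Let $S$ be the once-punctured torus. Every nonempty multicurve is a multiple of one simple geodesic. Hence $\sum_\gamma\ell_X(\gamma)^{-s}=Z_X(s)/\zeta(s)$, where $\gamma$ runs over the simple closed geodesics. By Theorem 2 this series is meromorphic on $\mathbb C$ for every $X$. We first check that the numerator does not usually cancel the zeros of the denominator.

**Lemma 6.1.** *If $0<\operatorname{Re}s<1$, then $Z_X(s)\ne0$ for almost every $X$.*

*Proof.* Since $Z_X(s)$ is analytic in $X$, it suffices to find one such $X$. By [MR1], nonempty multicurves correspond to nonzero pairs $\pm(j,k)\in\mathbb Z^2$, and length extends to a norm $\ell$ on $\mathbb R^2$. Take the torus on which the geodesics $(0,1)$ and $(1,0)$ meet at a right angle, with lengths $\lambda$ and $w$. Then $\sinh(\lambda/2)\sinh(w/2)=1$. We let $\lambda\to0$, so that $w\to\infty$.

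The function $f(u)=\ell(1,u)$ is convex and $\lambda$-Lipschitz. Multiplying matrices gives $\cosh(f(k)/2)=\cosh(w/2)\cosh(k\lambda/2)$ for integers $k$. Hence
$$f(u)=w+\lambda|u|+O(1)\qquad(u\in\mathbb R).$$

Put $G_j(u)=(jf(u/j))^{-s}$ and $\vartheta=\operatorname{Re}s$. For $\vartheta>2$, Euler–Maclaurin summation in $k$ gives
$$Z_X(s)=\zeta(s)\lambda^{-s}+\zeta(s-1)\int_{\mathbb R}f(u)^{-s}du+\frac12\sum_{j\ge1}\int_{\mathbb R}\{u\}(1-\{u\})\,dG_j'(u).$$
By convexity, $G_j'$ has total variation $O_s(\lambda(jw)^{-\vartheta-1})$. So the last sum is holomorphic for $\vartheta>0$, and is $O_s(\lambda w^{-\vartheta-1})$ there. Also
$$\int f(u)^{-s}du=\frac{2w^{1-s}}{(s-1)\lambda}+\int\big(f(u)^{-s}-(w+\lambda|u|)^{-s}\big)du.$$
The last integral is holomorphic for $\vartheta>0$, and is $O_s(w^{-\vartheta}/\lambda)$. For $0<\vartheta<1$ we conclude that
$$\lambda w^{s-1}Z_X(s)\longrightarrow\frac{2\zeta(s-1)}{s-1}.$$
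This limit is nonzero, because $\zeta$ has no zeros with real part in $(-1,0)$. ∎

*Proof of Theorem 3.* Fix $X$ for which Theorem 1 holds and $Z_X$ vanishes at no nontrivial zero of $\zeta$. Almost every $X$ has these properties. Let $b$ be the leading coefficient of $P_X$, and put $E(x)=M_X(x)-1-bx^2$. Then $E(x)\ll x^\epsilon$ for $x\ge1$, and $E(x)=-bx^2$ near $0$. Möbius inversion gives $c_X=b/\zeta(2)$ and
$$R(L):=R_X(L)=\sum_{k\ge1}\mu(k)E(L/k).$$
Write $\widehat F(s)=\int_0^\infty F(x)x^{-s-1}dx$. Then $\widehat E(s)=Z_X(s)/s$ for $0<\operatorname{Re}s<2$, and
$$\widehat R(s)=\frac{Z_X(s)}{s\,\zeta(s)}\qquad(1<\operatorname{Re}s<2).$$

Suppose the upper limit in (a) were less than some $\vartheta\in(0,\Theta)$. By Cauchy–Schwarz, $\widehat R$ would be holomorphic in $\vartheta<\operatorname{Re}s<2$. But $\zeta$ has a zero in this strip, and $Z_X$ does not vanish there. This proves the lower bound in (a).

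For the upper bounds, write $E=\sum E_Y$ over $Y=1,2,4,\dots$. Here $E_1$ is the restriction of $E$ to $(0,2)$, and $E_Y$ is its restriction to $[Y,2Y)$ for $Y\ge2$. Then $E_Y$ is $O(Y^\epsilon)$ and has total variation $O(Y^2)$. Put $R_Y(L)=\sum_k\mu(k)E_Y(L/k)$, which vanishes for $Y>L\geq1$. Trivially,
$$R_Y(L)\ll LY^{\epsilon-1}.\tag{4}$$
Partial summation with the classical bound $\sum_{k\le x}\mu(k)\ll xe^{-c\sqrt{\log x}}$ gives $R_Y(L)\ll Y^2Le^{-c\sqrt{\log L}}$. Taking the smaller of these two bounds for each $Y$ proves (c). It also completes (a) and (b) when $\Theta=1$.

Now suppose $\Theta<\vartheta<1$. Littlewood's argument [Ti, §14.2] gives $1/\zeta(s)\ll(1+|\operatorname{Im}s|)^\epsilon$ for $\operatorname{Re}s\ge\vartheta$.

The function $f(u)=E_Y(e^u)e^{-\vartheta u}$ has supremum and $L^2$ norm $O(Y^{\epsilon-\vartheta})$, and total variation $O(Y^{2-\vartheta})$. Thus
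$$\|f(\cdot+1/T)-f\|_2^2\ll Y^{2-2\vartheta+\epsilon}/T.$$
By Plancherel's theorem, for $T\ge1$,
$$\int_{T\le|y|\le2T}|\widehat E_Y(\vartheta+iy)|^2\,dy\ll Y^{2\epsilon-2\vartheta}\min(1,Y^2/T).\tag{5}$$
The integral over $|y|\le1$ is likewise $O(Y^{2\epsilon-2\vartheta})$.

For $0<|h|\le1$, put $R_Y^h(L)=h^{-1}\int_0^hR_Y(Le^u)\,du$. We apply Mellin inversion on $\operatorname{Re}s=\frac32$ and then shift the contour, which is allowed because $\widehat E_Y(s)\ll_Y1/|s|$. This gives
$$R_Y^h(L)=\frac1{2\pi i}\int_{\operatorname{Re}s=\vartheta}\frac{\widehat E_Y(s)}{\zeta(s)}\,\frac{e^{hs}-1}{hs}\,L^s\,ds.\tag{6}$$
Apply Plancherel's theorem and (5) to (6), and let $h\to0$ using Fatou's lemma. We obtain
$$\int_0^\infty R_Y(x)^2x^{-2\vartheta-1}dx\ll Y^{6\epsilon-2\vartheta}.$$
Summing the square roots over $Y$ shows that $\int_0^\infty R(x)^2x^{-2\vartheta-1}dx<\infty$. As $\vartheta>\Theta$ was arbitrary, this completes (a).

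Finally take $h=\pm L^{-2}$. Since $N_X$ is nondecreasing, $R(L)$ lies between the two corresponding values of $\sum_YR_Y^h(L)$, up to $O(1)$. Cauchy–Schwarz on dyadic ranges of (6), together with (5), gives
$$R_Y^h(L)\ll L^{\vartheta+\epsilon}Y^{1-\vartheta}\qquad(Y\le2L),$$
after renaming $\epsilon$. The bound (4) also holds for $R^h_Y$, and
$$\min\big(L/Y,\ L^\vartheta Y^{1-\vartheta}\big)\le L^{1/(2-\vartheta)}.$$
Summing over the $O(\log L)$ values of $Y$ proves (b). ∎

## 7. Exceptional surfaces and further questions

McShane and Rivin [MR2] observed that a supporting line of rational slope should force a large error term. The same mechanism works in every genus.

**Proposition 7.1.** *For a dense set of $X\in\mathcal T$ and all large $L$,*
$$\sup_{x\le L}|M_X(x)-P_X(x)|\ge L^{d-1}(\log L)^{-\star}.$$

*Proof.* Fix a point of $\mathbb R^d$ lying on no rational hyperplane. Let $\sigma_n$ be the cone of $\Delta_n$ containing it, and let $a_n(X)$ be the linear form which equals $\ell_{n,X}$ on $\sigma_n$.

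The cone $\sigma_n\cap\sigma_{n+1}$ has nonempty interior, so by Cramer's rule it contains $d$ linearly independent integer vectors of norm at most $n^\star$. Proposition 1.6 then gives $a_{n+1}-a_n=O(e^{-cn})$ on $U$. So the $a_n$ converge exponentially fast to a holomorphic limit $a$.

By Proposition 2.3 and bilinearity, $\{a(v),a(w)\}=\omega(v,w)$ for all $v,w\in\mathbb R^d$. Hence $X\mapsto a(X)$ is a local diffeomorphism on the interior of $K$, and $a(X)$ is rational for a dense set of $X$.

For such an $X$, choose $q'$ with $a(\mathbb Z^d)\subset\mathbb Z/q'$, and take $n=\lceil C\log L\rceil$ with $C$ large. The cone $\sigma_n$ contains at least $L^dn^{-\star}$ integer points of length at most $L-1$, and their lengths are all within $L^{-d}$ of $\mathbb Z/q'$. So $M_X$ increases by at least $L^{d-1}n^{-\star}$ on some interval of length $3L^{-d}$. On that interval $P_X$ changes by $O(1/L)$. ∎

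Three questions remain open.

1. Theorems 1 and 3 say nothing about any specified surface, so the conjecture of [MR2] for the modular torus itself is not settled here. Applying our method to it would require Diophantine information about the slopes of its unit ball.
2. Even when $\Theta=\frac12$, our pointwise exponent for a typical torus is $\frac23$. Reaching $\frac12$ for every $L$ appears to require cancellation in the sums $\sum_k\mu(k)e^{iz/k}$ beyond what the Riemann hypothesis is known to give.
3. In higher genus, Möbius inversion does not isolate the connected multicurves, and we obtain no improvement on [EMM] for a fixed topological type.
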